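\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb}
\usepackage[noadjust]{cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{The Thinnest Additive Bases of Every Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A set $A$ of nonnegative integers is a basis of order $h$ if every nonnegative integer is a sum of $h$ of its elements. A classical counting argument shows that the counting function of a basis satisfies $\limsup A(X)/X^{1/h}\ge c_h$, where $c_h=(h!)^{1/h}/\Gamma(1+1/h)$. Bases with the right order of growth have been known since 1937, but the best constant has remained undetermined, even for $h=2$. We prove that for every $h\ge2$ there is a basis with $A(X)\sim c_hX^{1/h}$. This settles the problem of the thinnest basis and determines the additive spectrum of every order, including its endpoint. The construction has a modulation layer, which represents each large integer many times, and a synchronization layer, which uses comma-free markers to remove the surplus representations.
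\end{abstract}

\begin{IEEEkeywords}
Additive basis, thin basis, additive spectrum, comma-free code, difference system of sets, postage stamp problem.
\end{IEEEkeywords}

\section{Introduction}
\IEEEPARstart{T}{he} subject of this paper is how sparse a set of integers can be if sums of a fixed number of its elements are to produce every natural number. We treat it as a problem of synchronization, in which the summands must avoid duplicating other sums although none of them knows its partners.

Let $h\ge2$. A set $A=\{a_1<a_2<\cdots\}$ of nonnegative integers is a \textit{basis of order} $h$ if every nonnegative integer is a sum of $h$ not necessarily distinct elements of $A$. It is an \textit{asymptotic basis} if this holds with finitely many exceptions. Write $A(X)$ for the number of elements not exceeding $X$. A basis is \textit{thin} if $A(X)=O(X^{1/h})$, which is the least possible order of growth.

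Rohrbach \cite{Rohrbach} asked whether thin bases exist, and Raikov \cite{Raikov} and St\"ohr \cite{Stohr1} obtained them by distributing binary digits among the summands. The next question, which goes back to St\"ohr's survey \cite{Stohr2}, is how small
\[\overline d(A)=\limsup_{X\to\infty}A(X)/X^{1/h}\]
can be. The classical lower bound (see \cite{Cassels,HR}) is
\[\overline d(A)\ge c_h=\frac{(h!)^{1/h}}{\Gamma(1+1/h)}.\]
For $h=2$ this is $\sqrt{8/\pi}=1.595\ldots$, while the smallest value we know of in the literature is Hofmeister's $2\sqrt{5/3}=2.581\ldots$ \cite{Hofmeister}. Constructions for general $h$ are given in \cite{Blomer}.

Digit constructions have the further drawback that $A(X)/X^{1/h}$ oscillates. Cassels \cite{Cassels} found bases with $a_j\sim\alpha j^h$ for some $\alpha>0$ (see also \cite{Schmitt}). The set of all $\alpha$ that occur for asymptotic bases is the \textit{additive spectrum} of order $h$. Nathanson \cite{Nathanson} proved that it equals $(0,\eta_h)$ or $(0,\eta_h]$ for some $\eta_h\le1/h!$. To our knowledge, neither $\eta_h$ nor the status of the endpoint has been determined for any $h\ge2$.

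The difficulty is visible on a single interval. The best published bases of order two with $m$ elements, due to Kohonen \cite{Kohonen}, cover an interval of length about $\frac{85}{294}m^2$, which corresponds to the constant $1.859\ldots$. They consist of arithmetic progressions in three directions, and sums of two progressions in the same direction are wasted. When many representations are wanted instead of one, related extremal problems are governed by continuous densities \cite{CRV,Kravitz}. It is multiplicity one that is hard, because almost no two sums may coincide.

Our approach resembles a design of Fujiwara \cite{Fujiwara}, whose terminology we use. To synchronize pulse position modulation, he reserves some coordinates for fixed markers, placed according to one of Levenshtein's difference systems of sets \cite{Levenshtein}, and leaves the others to an independent modulation layer. The markers make the code comma-free, so that a splice of two codewords is never accepted as a codeword. In our setting the coordinates are residues modulo prime powers. A summand puts markers on some of them, and a marker can be read from a sum only if all $h$ summands have put one on the same coordinate. We arrange that this does not happen for a splice of different representations. The markers can then assign disjoint sets of integers to representations that would otherwise collide.

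The main result is that the lower bound $c_h$ is attained for every $h$, by a basis for which $A(X)/X^{1/h}$ converges. We borrow several ideas. Lines with Vandermonde directions are used in Davydov's concatenation of covering codes (see \cite{DMP}). Sets whose sums and differences have very different sizes go back to Haight \cite{Haight}. The aim of making a sum reveal only a prescribed function of its summands comes from additive randomized encodings \cite{HIKR,BEGI}. No theorem from these papers is needed. We use only Singer's difference sets, standard facts about primes, and Karamata's Tauberian theorem.

\section{The construction}
We prove the following theorem.

\begin{theorem}\label{main}
For every $h\ge2$ there is a basis $A$ of order $h$ with $A(X)\sim c_hX^{1/h}$. Every asymptotic basis $A$ of order $h$ has $\overline d(A)\ge c_h$.
\end{theorem}

The proof occupies three subsections. Subsection~\ref{sync} shows how to thin out a family of progressions by a factor $K$ so that $K^h$ representations of an integer are traded for one. Subsection~\ref{mod} supplies progressions to which this applies. Subsection~\ref{comb} combines the two and repairs the few integers that are missed.

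Fix $h$. We work by \textit{scales}, where scale $k$ concerns integers of size roughly $2^{hk}$. We need integer parameters
\[W\ll C\ll K\ll r_1\ll r_2\ll r_3\ll k,\]
all functions of $k$. Formally, let $\Phi$ be a strictly increasing integer function that grows fast enough for the finitely many estimates below, and let $\Psi(t)=\max\{u:\Phi(u)\le t\}$. Put $r_3=\Psi(\lfloor\log_2k\rfloor)$, $r_2=\Psi(r_3)$, and so on down to $W=\Psi(C)$. Each parameter is nondecreasing, tends to infinity, and grows by at most one when $k$ doubles. It therefore varies by at most one on the scales within $100W$ of $k$, and only these interact with $k$.

Parameters are evaluated at the scale under discussion, and finitely many small scales are discarded. We write $O_p(\cdot)$ when the implied constant depends only on $p$ and $h$. Such a constant is negligible compared with any fixed function of a later parameter that tends to infinity. All $o(1)$ terms are uniform as $k\to\infty$.

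For a vector $\xi=(\xi_0,\dots,\xi_{h-1})$, let $\phi(\xi)=\sum_j\xi_j$, and let $\boldsymbol e=(1,0,\dots,0)$. For a power of two $n$, put
\[\Lambda_n=\{(z_0,z_1n,\dots,z_{h-1}n^{h-1}):z_j\in\Z\}.\]
We call the $z_j$ the \textit{digits} of such a vector and write $\|\cdot\|_n$ for their largest absolute value.

\subsection{Synchronization layer}\label{sync}
A \textit{system} consists of strands and teams. A \textit{strand} $x$ has a scale $k(x)$ and a vector $v_x\in\Z^h$. It stands for a progression of vectors $iv_x$, and $i$ is called the \textit{index}. A \textit{team} $T$ is a set of $h$ strands, with positions $0,\dots,h-1$ fixed arbitrarily. It has one scale $k$, a \textit{label} in $\{0,\dots,\rho_k-1\}$, a vector $\sigma_T\in\Z^h$, and an integer $b_T$. We require the following.
\begin{itemize}
\item[(S1)] $\rho_k\sim K^h$, and each scale has $O_K(1)$ strands.
\item[(S2)] The strands of a team of scale $k$ have scales in $[k-W,k]$.
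\item[(S3)] If $x\in T$, then $C(k(x))!\,\Lambda_{2^{k(x)}}\subseteq\sum_{y\in T}\Z v_y$.
\end{itemize}
By (S3), the vectors of a team are independent modulo every prime greater than $C$.

\begin{theorem}\label{syncthm}
For every system there are sets $B_x\subseteq\Z\times\Z^h$ with the following properties.

(a) The set $B_x$ is periodic in its first coordinate, with a period $N_x=O_{r_3}(1)$ coprime to $C!$, and has at most $(1+o(1))N_x/K$ elements per period. If $(i,\beta)\in B_x$, then $\beta\in C!\,\Lambda_{2^{k(x)}}$ and $\|\beta\|_{2^{k(x)}}=O_{r_3}(1)$.

(b) For each scale $k$ there is an odd number $L_k=O_{r_2}(1)$ such that a proportion $1-o(1)$ of the classes $\zeta\in\Z^h/L_k\Z^h$ are \textit{good} in the following sense. For every integer $z$ there is a label $\lambda=\lambda(k,\zeta,z)<\rho_k$ such that, whenever $T$ is a team of scale $k$ and label $\lambda$ and $\xi\in\sum_{x\in T}\Z v_x$ satisfies
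\[\xi\equiv\zeta+\sigma_T\pmod{L_k},\qquad b_T+\phi(\xi)=z,\]
we have $\xi=\sum_{x\in T}(i_xv_x+\beta_x)$ with $(i_x,\beta_x)\in B_x$.
\end{theorem}

Thus every strand is thinned by a factor $K$, but for each $z$ the teams with one particular label still work. The proof takes up the rest of this subsection. We begin with the sets from which some of the markers are drawn.

\begin{lemma}\label{signs}
There is a function $\delta(N)\to0$ such that, for large $N$, there are $D_0,\dots,D_{h-1}\subseteq\Z_N$ of size at most $(1+\delta(N))N^{1/h}$ with $D_0+\dots+D_{h-1}=\Z_N$ and
\[|\pm D_0\pm\dots\pm D_{h-1}|\le\delta(N)N\]
whenever both signs occur.
\end{lemma}
\begin{IEEEproof}
It suffices to treat a fixed $\delta\in(0,1)$. Choose $M$ with $(2/3)^M2^{h+1}\le\delta$. For every prime $p$, Singer's theorem \cite{Singer} gives a set $S$ of $p+1$ residues modulo $p^2+p+1$ such that $S-S$ contains every residue. For $p\ge7$, the set $S+S$ contains at most two thirds of them.

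Take $M\binom h2$ such sets with pairwise coprime moduli. This is possible by Dirichlet's theorem, on choosing each $p$ congruent to $-1$ modulo the earlier moduli. Assign $M$ of the sets to each pair $j<j'$, and let $Q$ be the product of the moduli. Define $E_j\subseteq\Z_Q$ as a Cartesian product. Its factor at a set $S$ is $S$ if $j$ is the smaller member of the assigned pair, $-S$ if it is the larger member, and $\{0\}$ otherwise. Then $\sum E_j=\Z_Q$, and a sum with both signs has at most $(2/3)^MQ$ elements. If the primes are large, then $Q\le\prod|E_j|\le(1+\delta/2)Q$.

Regard $E_j$ as a subset of $[0,Q)$, and put $\ell_j=\lceil(1+\delta/2)N^{1/h}/|E_j|\rceil$ and
\[D_j=E_j+Q\ell_0\cdots\ell_{j-1}\{0,\dots,\ell_j-1\}.\]
For large $N$ the sizes are as required, and $N+hQ\le Q\prod\ell_j\le2^hN$. The sum of the $D_j$ contains all integers in $[hQ,Q\prod\ell_j)$, and hence all residues modulo $N$. A sum with both signs lies in an interval of length $2^hN+hQ$ and in at most $(2/3)^MQ$ classes modulo $Q$. It therefore has at most $\delta N$ elements.
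\end{IEEEproof}

For a prime $q$, let $R_q=\Z/q^h\Z$ and $V_q=R_q^h$, and let $H_q$ be the kernel of $\phi:V_q\to R_q$. A set of $h$ vectors is a basis of $V_q$ exactly when it is independent modulo $q$. By default, a strand with index $i$ \textit{sends} $iv_x\in V_q$ on the prime $q$.

A \textit{channel} changes this on one prime. It has a prime $q$ and a scale $k$. A strand is \textit{active} in it if $|k(x)-k|\le3W(k)$, and a team \textit{meets} it if the team has an active strand. An active strand sends $iu+m\boldsymbol e$ on $q$, for a \textit{direction} $u$ and a \textit{marker} $m$ to be specified. The direction of an inactive strand is $v_x$. By (S2), a team that shares a strand with a team of scale $k$ consists entirely of active strands.

We open channels in three rounds. Those of round $\nu$ receive primes in $[r_\nu,(1+1/W)r_\nu]$, and channels whose scales are within $20W$ receive different primes. The number of channels per scale will be bounded in terms of the parameter preceding $r_\nu$, so the prime number theorem allows a greedy assignment. The teams of any one scale then meet at most one channel on each prime.

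A \textit{marker channel} comes with a set of teams of its own scale, called its \textit{benches}. For each bench $T$ and each $x\in T$ there is a \textit{seat} $(T,x)$ with a direction $u_{T,x}\in H_q$. An active strand $x$ either takes one of its seats and sends $iu_{T,x}+m\boldsymbol e$, or stays unseated and sends $iu_x$. In the first case $\phi$ of the vector sent is the marker $m$, whatever the index.

\begin{lemma}\label{directions}
The directions of a marker channel can be chosen so that the following hold.
\begin{enumerate}
\item The seat directions of each bench span $H_q$ and have sum zero.
\item The directions of a team meeting the channel form a basis of $V_q$ whenever at most $h-1$ of its strands are seated.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Choose each $u_x$ uniformly in $V_q$, and the directions of each bench uniformly in $H_q$ subject to having sum zero. Make these choices independently. Any $h-1$ seat directions are then independent and uniform in $H_q$.

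In 2), a team with a seated strand has only active strands, so its remaining directions are uniform in $V_q$. A team with no seated strand has uniform directions together with some of its vectors $v_x$, and the latter are linearly independent. Hence each of the $O_K(1)$ requirements fails with probability $O(1/q)$.
\end{IEEEproof}

A fully seated bench produces only one value of $\phi$, but it produces each vector with that value $q^h$ times. We use this surplus to thin the strands.

Suppose that a strand $x$ has chosen its seats in the marker channels of round $\nu$. For each chosen seat, take digit number $j$ in the base $q$ expansion of $i\bmod q^h$, where $q$ is the prime of the channel and $j$ is the position of $x$ on the bench. The sum of these digits modulo $r_\nu(k(x))$ is the \textit{checksum} of $i$. Fix a least frequent value of the checksum, and call $i$ \textit{admissible} if it has this value. The admissible indices have density at most $1/r_\nu(k(x))$.

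\begin{lemma}\label{checksum}
Let the strands of a team $T$ have fixed seats and markers in one round of marker channels. Suppose that they are all seated in exactly one channel of the round, with prime $q_0$, and that they sit there on the bench $T$. Let $\xi_q\in V_q$ be given for each channel of the round met by $T$. If the markers on $q_0$ have sum $\phi(\xi_{q_0})$, then there are admissible indices for which the vectors sent have sum $\xi_q$ on each of these primes.
\end{lemma}
\begin{IEEEproof}
For $q\ne q_0$ the directions form a basis, which determines the indices modulo $q^h$. On $q_0$, subtracting the marker terms from $\xi_{q_0}$ leaves an element of $H_{q_0}$. Hence there is a solution $(i_0,\dots,i_{h-1})$, and $(i_0+t,\dots,i_{h-1}+t)$ is a solution for every $t\in R_{q_0}$.

Choosing the digits of $t$ from the lowest upwards, we can prescribe digit $j$ of $i_j+t$ for all $j$ simultaneously. Since $q_0\ge r_\nu(k(x))$ for each $x\in T$, we can give all $h$ checksums their required values. The Chinese remainder theorem completes the proof.
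\end{IEEEproof}

\textit{First round.} Every team $T$ receives a marker channel of its scale, with prime $q_T$ and with $T$ as its only bench. The strands of $T$ always take their seats there. Apply Lemma~\ref{signs} with $N=q_T^h$, and denote the resulting sets by $D_{T,x}$ for $x\in T$.

Each strand chooses a \textit{first message} $c\in\{0,\dots,M_x-1\}$, where $M_x\sim r_1$ is at least as large as all its sets $D_{T,x}$. Its marker in the channel of $T$ is entry $c$ of a fixed list, possibly with repetitions, of all elements of $D_{T,x}$. The same message is used in all channels of this round.

\textit{Second round.} A \textit{splice} on a team $T$ is a choice of teams $T_x\ni x$ for $x\in T$ that have a common scale and are not all equal. Let $T_1,\dots,T_p$ be the distinct teams chosen, and put
\[I_j=\{x\in T:T_x=T_j\},\qquad J_j=T_j\setminus I_j.\]
All these sets are nonempty, and the $I_j$ partition $T$. The splice is \textit{critical} if $p=2$ and $J_1\cup J_2$ is a team $U$. In that case $J_1$ and $J_2$ are disjoint. Moreover $U\ne T$, since otherwise $T_1=T_2=T$.

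Consider a noncritical splice and first messages $c_{j,x}$ for $x\in J_j$, where $c_{j,x}\ne c_{j',x}$ whenever $j\ne j'$ and $x\in J_j\cap J_{j'}$. For each such choice, open a channel at the scale of the $T_j$. An active strand $x$ with first message $c$ sends $iu_{x,c}$ there. We require that every team meeting the channel have a basis of directions for all first messages, and that
\begin{equation}\label{common}
\sum_{x\in J_j}u_{x,c_{j,x}}=w\qquad(1\le j\le p)
\end{equation}
for one vector $w\not\equiv0\pmod q$.

To find such directions, choose $w$ uniformly, and then choose the $u_{x,c}$ uniformly subject to (\ref{common}). The sets $\{(x,c_{j,x}):x\in J_j\}$ are pairwise disjoint. A team with given messages contains at most one of them. Indeed, if it contained those numbered $j$ and $j'$, then $|I_j|+|I_{j'}|\ge h$, and the splice would be critical. The active directions of the team are therefore independent and uniform. Each of the $O_{r_1}(1)$ requirements thus fails with probability $O(1/r_2)$, and suitable directions exist.

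We now show that these two rounds almost always exclude splices. Let $\mathcal P_k$ be the set of primes of the channels opened so far that are met by teams of scale $k$, and put $L_k=\prod_{q\in\mathcal P_k}q^h$. The $k$-\textit{state} of a strand is its first message together with its index modulo $L_k$.

For a team $T$ of scale $k$ and $\zeta\in\Z^h/L_k\Z^h$, we fix a tuple $S_T(\zeta)$ of $k$-states, admissible in the first round, whose vectors have sum $\zeta+\sigma_T$ on every prime of $\mathcal P_k$. To do so, first choose messages whose markers on $q_T$ have sum $\phi(\zeta+\sigma_T)$, by a rule depending only on $\zeta\bmod q_T^h$. Lemma~\ref{checksum} then gives the indices on the first-round primes met by $T$. On every other prime the directions form a basis.

Clearly $S_T(\zeta)$ determines $\zeta$. Also, if $\zeta$ is uniform and $q\in\mathcal P_k\setminus\{q_T\}$, then, conditionally on the messages, the indices of $S_T(\zeta)$ modulo $q^h$ are uniform in $R_q^h$.

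Call $(k,\zeta)$ \textit{separated} if, whenever distinct teams $T,T'$ of scale $k$ share a strand, that strand has different messages in $S_T(\zeta)$ and $S_{T'}(\zeta)$. Call $(k,\zeta)$ \textit{comma-free} if it is separated and the following never occurs:
\begin{quote}
There are a team $T$ of scale $k$, a separated pair $(k',\zeta')$, and a splice $(T_x)$ on $T$ of scale $k'$, such that each $x\in T$ has the same message and the same index residues on $\mathcal P_k\cap\mathcal P_{k'}$ in $S_T(\zeta)$ as in $S_{T_x}(\zeta')$.
\end{quote}

\begin{lemma}\label{commafree}
For a proportion $1-o(1)$ of the classes $\zeta$, the pair $(k,\zeta)$ is comma-free.
\end{lemma}
\begin{IEEEproof}
Take $\zeta$ uniformly. The message of $x$ in $S_T(\zeta)$ has any given value with probability at most $q_T^{-h}\prod_{y\ne x}|D_{T,y}|=O(1/r_1)$. Different teams use different primes, so their messages are independent. Hence separation fails with probability $O_K(1/r_1)$.

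There are $O_K(1)$ splices on teams of scale $k$. Fix one, on $T$, and suppose that the forbidden event occurs for it.

First let the splice be critical, with $U=J_1\cup J_2$. Both $T$ and the $T_j$ meet the channel of $U$. Let $g_x$ be the vector sent on $q_U$ by $x$ in $S_T(\zeta)$. Apply $\phi$ to the equations for $S_{T_1}(\zeta')$ and $S_{T_2}(\zeta')$ on $q_U$, and subtract. This shows that
\[\sum_{x\in I_1}\phi(g_x)-\sum_{x\in I_2}\phi(g_x)\]
belongs to the set
\[\phi(\sigma_{T_1}-\sigma_{T_2})+\sum_{y\in J_2}D_{U,y}-\sum_{y\in J_1}D_{U,y},\]
which does not depend on $\zeta'$ and has density at most $\delta(q_U^h)$. Since $U\ne T$, the directions of $T$ on $q_U$ form a basis, so $\phi$ of one of them is a unit. Conditionally on the messages, the displayed difference is therefore uniform in $R_{q_U}$. The event has probability at most $\delta(q_U^h)$.

Now let the splice be noncritical. Because $(k',\zeta')$ is separated, the messages of the $J_j$ in $S_{T_j}(\zeta')$ specify one of the $O_{r_1}(1)$ channels opened for this splice. Fix that channel, with prime $q\in\mathcal P_k\cap\mathcal P_{k'}$, and condition on the messages in $S_T(\zeta)$. The directions of all the $T_j$ on $q$ are now fixed.

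The indices of the strands $x\in T$ in $S_{T_x}(\zeta')$ are then given by a fixed affine map of $\zeta'\bmod q^h$, from $V_q$ to $R_q^h$. By (\ref{common}), adding $w$ changes only the indices of $J_j$ in the solution for $T_j$. So the map is invariant under adding $w$, and its image has density at most $1/q$. The indices of $S_T(\zeta)$ on $q$ are uniform and must lie in this image. The event thus has probability $O_{r_1}(1/r_2)$. Summing over all splices proves the lemma.
\end{IEEEproof}

\textit{Third round.} For every comma-free pair $(k,\zeta)$, open a marker channel of scale $k$ whose benches are all the teams of scale $k$. A strand $x$ takes the seat $(T,x)$ if its $k$-state is the one it has in $S_T(\zeta)$. By separation it takes at most one seat in each channel. Its seats depend on its first message and on its index modulo primes of the first two rounds. Third-round admissibility is defined separately for each value of these data.

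If the channel has prime $q$, put $\theta=\lceil q\rho_k^{-1/h}\rceil$. Each strand chooses a \textit{second message} $c'\in\{0,\dots,M'_x-1\}$, where $M'_x\sim r_3/K$ is at least the value of $\theta$ in every channel in which it has a seat. In position $j$ of a bench $T$ it uses the marker $c'\theta^j$. In position $0$ it also adds $\lambda\theta^h-b_T$, where $\lambda$ is the label of $T$. The markers of the bench can therefore have any sum in
\begin{equation}\label{labels}
[\lambda\theta^h,(\lambda+1)\theta^h)-b_T.
\end{equation}

\begin{IEEEproof}[Proof of Theorem \ref{syncthm}]
Let $N_x$ be the product of $q^h$ over the primes $q\in[r_1/3,3r_3]$, with parameters at scale $k(x)$. For each pair of messages and each index $i$ admissible in both the first and third rounds, put $(i,\beta)$ into $B_x$. Here $\beta$ is the unique vector in $C!\,\Lambda_{2^{k(x)}}$ with digits in $[0,C!N_x)$ such that, for each $q\mid N_x$, the vector sent on $q$ is $iv_x+\beta$. The number of pairs per period is at most
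\[N_x\cdot\frac{M_x}{r_1}\cdot\frac{M'_x}{r_3}=(1+o(1))\frac{N_x}{K}.\]
This proves (a).

For (b), let $(k,\zeta)$ be comma-free, and let $q_0$ be the prime of its channel. Since $\rho_k\theta^h\ge q_0^h$, the least nonnegative residue of $z$ modulo $q_0^h$ lies in $[\lambda\theta^h,(\lambda+1)\theta^h)$ for some $\lambda<\rho_k$. Take this label, and let $T$ and $\xi$ be as in the statement.

Let $\mathcal P$ be the set of primes in $[r_1/2,2r_3]$ at scale $k$. They divide $N_x$ for all $x\in T$, and they include every prime on which the seats, checksums or vector $\beta$ of such a strand depend. We choose messages and index residues so that the vectors sent have sum $\xi$ on all of $\mathcal P$.

On $\mathcal P_k$ we use $S_T(\zeta)$. On the other primes on which $T$ meets no channel, the $v_x$ form a basis and determine the residues. This fixes all third-round seats. In the channel of $(k,\zeta)$ the team sits on its own bench.

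Suppose that it is fully seated in the channel of $(k',\zeta')$, on seats $(T_x,x)$. By comma-freeness the $T_x$ are all equal, and hence equal to $T$. Then $k'=k$ and $S_T(\zeta')=S_T(\zeta)$, so $\zeta'=\zeta$. Thus $T$ is fully seated in exactly one third-round channel. By (\ref{labels}) we can choose second messages whose markers there have sum $z-b_T=\phi(\xi)$ modulo $q_0^h$. Lemma~\ref{checksum} supplies the remaining residues.

These choices determine vectors $\beta_x$. By (S3) there are integers $i_x$ with $\sum i_xv_x=\xi-\sum\beta_x$. Since the $v_x$ form a basis on every prime of $\mathcal P$, the $i_x$ have the residues just chosen. Hence $(i_x,\beta_x)\in B_x$. Lemma~\ref{commafree} now gives (b).
\end{IEEEproof}

\subsection{Modulation layer}\label{mod}
We next build a system that represents almost every integer once with each label. Like a difference system of sets, it relies only on combinations of elements from different parts. Its density follows the function
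\[f(y)=\frac{c_h}{h}\,y^{1/h-1}\qquad(y>0).\]
We have $\int_0^Xf=c_hX^{1/h}$. By Dirichlet's integral, the $h$-fold convolution of $f$ is the constant $c_h^h\Gamma(1+1/h)^h=h!$.

Put $X_k=C(k)2^{hk}$. The \textit{targets} of scale $k$ are the integers in $[X_k,X_{k+1})$. Divide this interval into $W$ equal intervals $\Omega_s$, whose names $s$ are the \textit{types} of scale $k$. Give these types the numbers $t_s=2^k,3\cdot2^k,\dots,(2W-1)2^k$, and put
\begin{gather*}
v_s=(1,t_s,\dots,t_s^{h-1}),\qquad d_s=\phi(v_s),\\
b_s=\lceil Kd_s\sup\nolimits_{\Omega_s}f\rceil.
\end{gather*}
The $t_s$ are distinct across all scales. Also $b_s=O_K(1)$, and $b_s$ is at least $K$ divided by a function of $C$. A \textit{point} is a triple $(s,b,i)$ with $0\le b<b_s$ and $id_s\in\Omega_s$. Its \textit{offset} is $b$ and its \textit{value} is $id_s+b$.

For targets of scale $k$, put $n=2^{k-W}$. A \textit{representation} of a target is a set of $h$ points, of distinct types with scales in $[k-W,k]$, whose values add up to the target. For these types, the numbers $t_s/n$ are distinct integers below $4^{W+1}$. Put $\Delta=\Delta(W)=((4^{W+1})!)^{h^2}$. Vandermonde's formula shows that any $h$ of these types satisfy
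\begin{equation}\label{vand}
\Delta\Lambda_n\subseteq\sum_s\Z v_s\subseteq\Lambda_n.
\end{equation}
The coefficients of $\xi\in\Lambda_n$ in the basis $(v_s)$ are $O_W(\|\xi\|_n)$.

In particular, adding the coefficients of a vector in $\Delta\Lambda_n$ of norm at most $\Delta n$ to the indices moves each $id_s$ by $O_W(n^h)$. This is less than $|\Omega_s|/W$, because $|\Omega_s|\ge(C-1)n^h/W$. We say that a number in $\Omega_s$ has \textit{depth} $j$ if it is at distance at least $j|\Omega_s|/W$ from both ends. A representation is \textit{deep} if all its numbers $id_s$ have depth one.

\begin{lemma}\label{count}
Every target $z$ of scale $k$ has at least $(1-o(1))K^h$ deep representations.
\end{lemma}
\begin{IEEEproof}
Consider sets of $h$ points with distinct types of scales in $[k-W,k]$, depth two, and offsets $b<b_s-\Delta$. Write an integer $d\in[0,\Delta n^h)$ as $b'+\Delta\phi(\xi)$, with $0\le b'<\Delta$, $\xi\in\Lambda_n$ and $\|\xi\|_n<n$. Add $b'$ to the offset of the first point, and add the coefficients of $\Delta\xi$ to the indices. This maps the sets with sum $z-d$ injectively to deep representations of $z$. By averaging over $d$, it suffices to find $(1-o(1))K^h\Delta n^h$ such sets with sum in $(z-\Delta n^h,z]$.

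Take real numbers $y_s\in\Omega_s$ of depth three and round them down to multiples of $d_s$. Rounding and adding the offsets changes their sum by $o(n^h)$. Each tuple of indices accounts for volume at most $\prod d_s$, and
\[(b_s-\Delta)/d_s\ge(1-o(1))Kf(y_s).\]
The number of sets is therefore at least
\[(1-o(1))\frac{K^h}{h!}\int f(y_1)\cdots f(y_h)\,dy.\]
Here $\sum y_j$ ranges over an interval of length $(1-o(1))\Delta n^h$, and the $y_j$ must lie at depth three in distinct intervals $\Omega_s$ of the permitted scales.

Without the last restriction, the integral equals $h!$ times the length of the interval. For a fixed sum, rescale the $y_j$ to the unit simplex. The excluded points have a coordinate that is $O(2^{-hW})$, two coordinates within $O(1/W)$, or a coordinate not of depth three. They form a set of Lebesgue measure $o(1)$. The rescaled integrand is a fixed integrable function, so they contribute a proportion $o(1)$.
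\end{IEEEproof}

Fix integers $\rho_k\sim K^h$ such that every target of scale $k$ has at least $\rho_k$ deep representations. Write each target uniquely as
\[z=an^h+\phi(\tilde z),\]
where $a\in\Z$ and $\tilde z\in\Lambda_n$ has digits in $[0,n)$. Note that $n^h$ divides $X_k$ and $X_{k+1}$. A \textit{cell} is a set of targets with the same $a$ and the same class of $\tilde z$ modulo $\Delta\Lambda_n$.

In each cell choose a target $z^*$ and $\rho_k$ distinct deep representations of it, and label them $0,\dots,\rho_k-1$. For any $z$ in the cell, add the coefficients of $\tilde z-\tilde z^*$ to their indices. This gives $\rho_k$ distinct labeled representations of $z$. Call $z$ \textit{inner} if all digits of $\tilde z$ lie in $[n/W,n-n/W)$.

We now cut the progressions into strands. For a type $s$ of scale $k$, divide $\Z$ into blocks of length $\lfloor2^k/C\rfloor$, and keep the blocks containing an index $i$ with $id_s\in\Omega_s$. A strand $x$ consists of the type $s$, an offset $b_x<b_s$, one of these blocks, and a residue class of indices modulo $\Delta(W+1)$. Its scale is $k$ and its vector is $v_x=v_s$. Every point belongs to exactly one strand. The teams are the sets of strands that contain a labeled representation of an inner target.

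\begin{theorem}\label{modthm}
These strands and teams can be made into a system with the following property. For every inner target $z$ of scale $k$ and every $\lambda<\rho_k$, there are a team $T$ of scale $k$ and label $\lambda$, and indices $i_x^0$ in its strands, such that $\xi=\sum_{x\in T}i_x^0v_x$ satisfies
\[\xi=\tilde z+\sigma_T,\qquad b_T+\phi(\xi)=z.\]
\end{theorem}
\begin{IEEEproof}
Put $b_T=\sum_{x\in T}b_x$. Given a labeled representation of an inner target $z$ in $T$, with indices $i_x$ and $\xi=\sum i_xv_x$, give $T$ the scale of $z$, the label of the representation, and the vector $\sigma_T=\xi-\tilde z$. We must check that these depend only on $T$.

Suppose that $T$ also contains a labeled representation of $z'$, with indices $i'_x$ and vector $\xi'$. Each $i'_x-i_x$ is divisible by $\Delta$ and is $O_W(n/C)$. Hence $\xi'-\xi\in\Delta\Lambda_n$ and $\|\xi'-\xi\|_n<n/W$. As $z$ is inner, the digits of $\tilde z+\xi'-\xi$ lie in $[0,n)$. Thus $z'$ has the same scale and cell as $z$, and $\tilde z'-\tilde z=\xi'-\xi$.

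It follows that $\sigma_T$ is the same for both. Also, the two representations come from the same representation of $z^*$, so their labels agree. Conditions (S1) and (S2) hold by construction, and (S3) follows from (\ref{vand}).
\end{IEEEproof}

\subsection{Combining the layers}\label{comb}
Apply Theorem~\ref{syncthm} to this system. \textit{Extend} each strand $x$ to all indices in its residue class within distance $2^{k(x)/2}$ of its block. Let $A_0$ consist of all integers
\[b_x+\phi(iv_x+\beta),\]
where $(i,\beta)\in B_x$ and $i$ is an index of the extended strand $x$.

\begin{lemma}\label{bulk}
We have $A_0(X)\le(1+o(1))c_hX^{1/h}$. Every inner target $z$ of scale $k$ for which $\tilde z\bmod L_k$ is good is a sum of $h$ elements of $A_0$.
\end{lemma}
\begin{IEEEproof}
Extending the blocks, and completing those at the ends of $\Omega_s$, increases the number of indices by a factor $1+o(1)$. The indices of a strand form a progression whose difference is coprime to $N_x$ and whose length is much greater than $N_x$. By Theorem~\ref{syncthm}(a), type $s$ therefore contributes at most
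\[(1+o(1))\frac{b_s|\Omega_s|}{d_sK}=(1+o(1))\int_{\Omega_s}f\]
elements. They lie within $o(|\Omega_s|)$ of $\Omega_s$. Since $|\Omega_s|=o(X_k)$ for types of scale $k$, the first assertion follows.

For the second, take the label given by Theorem~\ref{syncthm}(b) for $z$ and $\zeta=\tilde z\bmod L_k$. Take $T$, $i_x^0$ and $\xi$ from Theorem~\ref{modthm}. Then
\[\sum_{x\in T}i_x^0v_x=\sum_{x\in T}(i_xv_x+\beta_x)\]
with $(i_x,\beta_x)\in B_x$. The differences $i_x^0-i_x$ are the coefficients of $\sum\beta_x$, which lies in $(C-1)!\,\Lambda_n$ and has norm $O_{r_3}(1)$. By (\ref{vand}) they are $O_{r_3}(1)$ and divisible by $(C-1)!/\Delta$, hence by $\Delta(W+1)$. So each $i_x$ belongs to its extended strand. Applying $\phi$ and adding $b_T$ gives the required sum.
\end{IEEEproof}

The targets not yet covered are few, and they have enough structure to be covered cheaply.

\begin{lemma}\label{repair}
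For each large $k$ there is a set $G_k$ of $o(X_k^{1/h})$ integers, all at least $\lfloor X_k/h\rfloor$, such that every target of scale $k$ not covered by Lemma~\ref{bulk} is a sum of $h$ elements of $G_k$.
\end{lemma}
\begin{IEEEproof}
Write $L=L_k$ and $\ell=\lceil n/(WL)\rceil$. Cover $[0,n)$ by $W$ consecutive intervals of length $\ell L$, starting at zero. Classify the targets by $a$, by the intervals containing the digits of $\tilde z$, and by the residues of these digits modulo $L$. Each class lies in a set
\[z_0+\Bigl\{L\sum_{j=0}^{h-1}t_jn^j:0\le t_j<\ell\Bigr\}\]
with $z_0\ge X_k$. The number of classes is $O(X_k/\ell^h)$.

Since $L$ is odd, the digits modulo $L$ correspond bijectively to $\tilde z\bmod L$. So only $o(X_k/\ell^h)$ classes have $\tilde z\bmod L$ not good. Only $O(X_k/(W\ell^h))$ classes contain a target that is not inner. Let $S$ be the set of the numbers $z_0$ for these two kinds of classes. Then $|S|=O_{r_2}(1)$ and $|S|\ell^h=o(X_k)$.

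Put $u=\lceil|S|^{1/h}\rceil$ and, for $1\le j<h$,
\begin{align*}
Y_0&=S+\{Lu^{h-1}t:0\le t<\ell/u^{h-1}\},\\
Y_j&=\{L(tn^j+t'u^{j-1}):0\le t<\ell,\ 0\le t'<u\}.
\end{align*}
The sum $Y_0+\dots+Y_{h-1}$ contains all the classes in question. Each summand has at most $u\ell+|S|=o(X_k^{1/h})$ elements. Add $\lfloor X_k/h\rfloor$ to each $Y_j$ with $j\ge1$, subtract $(h-1)\lfloor X_k/h\rfloor$ from $Y_0$, and let $G_k$ be the union of the resulting sets.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{main}]
Let $A$ be the union of $A_0$, the sets $G_k$, and a sufficiently long initial interval $\{0,1,\dots,z_1\}$. By Lemmas~\ref{bulk} and~\ref{repair}, it is a basis of order $h$. Only the sets $G_k$ with $X_k\le hX+h$ contribute to $A(X)$, and $X_k$ grows geometrically. Hence $\overline d(A)\le c_h$.

It remains to give the classical lower bound and to deduce the limit. Let $A$ be any asymptotic basis with $\overline d(A)=c<\infty$, and put $F(t)=\sum_{a\in A}\exp(-at)$. Partial summation gives, as $t\downarrow0$,
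\[F(t)\le(c+o(1))\Gamma(1+1/h)\,t^{-1/h}.\]
Let $R(z)$ count the multisets of $h$ elements of $A$ with sum $z$. Multisets with a repeated element contribute $O(F(t)^{h-1})$ to the generating function, so
\begin{equation}\label{gf}
\sum_zR(z)\exp(-zt)=\frac{F(t)^h}{h!}+O(F(t)^{h-1}).
\end{equation}
The left side is at least $(1-o(1))/t$. Therefore $c\ge c_h$, and if $c=c_h$, then $F(t)\sim(h!/t)^{1/h}$.

Karamata's theorem \cite[Section XIII.5]{Feller} states that if a measure on $[0,\infty)$ has Laplace transform asymptotic to $\gamma t^{-\alpha}$ as $t\downarrow0$, with $\alpha,\gamma>0$, then the measure of $[0,X]$ is asymptotic to $\gamma X^\alpha/\Gamma(1+\alpha)$. It gives $A(X)\sim c_hX^{1/h}$.
\end{IEEEproof}

\begin{corollary}\label{cor}
For every $h\ge2$ the following hold.
\begin{enumerate}
\item The additive spectrum of order $h$ is
\[\bigl(0,\ \Gamma(1+1/h)^h/h!\bigr].\]
\item There is a basis of order $h$ with $\sum_{z\le X}R(z)\sim X$. In particular, every integer $z\ge0$ has a representation, and almost every one has exactly one.
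\item There are sets of $m$ nonnegative integers whose $h$-fold sums contain all integers from $0$ to $(1-o(1))\Gamma(1+1/h)^hm^h/h!$, as $m\to\infty$.
\end{enumerate}
\end{corollary}
\begin{IEEEproof}
The basis of Theorem~\ref{main} has $a_j\sim c_h^{-h}j^h$, and no larger coefficient is possible. Nathanson's theorem that the spectrum is $(0,\eta_h)$ or $(0,\eta_h]$ gives 1). For 2), apply Karamata's theorem to (\ref{gf}). For 3), take the first $m$ elements of the basis, which represent every integer below $a_{m+1}$.
\end{IEEEproof}

For instance, the thinnest bases of order two have $a_j\sim\frac\pi8j^2$. Their initial segments raise the constant $85/294=0.289\ldots$ of \cite{Kohonen} for finite bases to $\pi/8=0.392\ldots$.

\section{Concluding remarks}
We have shown that the counting bound for bases of the natural numbers is attained in every order. Separating the construction into two layers was essential. The modulation layer could follow the ideal density because it was allowed many representations, and the synchronization layer removed the surplus without knowing what that density was. Since every channel affects only a short range of scales, the precision could improve along a single set, which is why the endpoint of the spectrum is attained.

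The result has limits. Our parameters grow extremely slowly, so we obtain no useful error term, whereas Cassels' bases satisfy $a_j=\alpha j^h+O(j^{h-1})$ with a smaller $\alpha$. It would be interesting to know how small the error can be at $\alpha=c_h^{-h}$. We also give no upper bound on the number of representations of the exceptional integers, so Corollary~\ref{cor} does not bear on the Erd\H{o}s--Tur\'an conjecture.

Finally, a basis for one finite interval need not be efficient at smaller scales, and we do not claim that part 3) of the corollary is optimal. For $h=2$ the published upper bound on the corresponding constant is $0.4585$ \cite{Yu}.

\begin{thebibliography}{99}
\bibitem{Rohrbach} H. Rohrbach, ``Ein Beitrag zur additiven Zahlentheorie,'' \emph{Math. Z.}, vol. 42, pp. 1--30, 1937.
\bibitem{Raikov} D. Raikov, ``\"Uber die Basen der nat\"urlichen Zahlenreihe,'' \emph{Mat. Sbornik}, vol. 2(44), pp. 595--597, 1937.
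\bibitem{Stohr1} A. St\"ohr, ``Eine Basis $h$-ter Ordnung f\"ur die Menge aller nat\"urlichen Zahlen,'' \emph{Math. Z.}, vol. 42, pp. 739--743, 1937.
\bibitem{Stohr2} A. St\"ohr, ``Gel\"oste und ungel\"oste Fragen \"uber Basen der nat\"urlichen Zahlenreihe I, II,'' \emph{J. Reine Angew. Math.}, vol. 194, pp. 40--65 and 111--140, 1955.
\bibitem{Cassels} J. W. S. Cassels, ``\"Uber Basen der nat\"urlichen Zahlenreihe,'' \emph{Abh. Math. Sem. Univ. Hamburg}, vol. 21, pp. 247--257, 1957.
\bibitem{HR} H. Halberstam and K. F. Roth, \emph{Sequences}. Oxford: Clarendon Press, 1966.
\bibitem{Hofmeister} G. Hofmeister, ``Thin bases of order two,'' \emph{J. Number Theory}, vol. 86, pp. 118--132, 2001.
\bibitem{Blomer} V. Blomer, ``Thin bases of order $h$,'' \emph{J. Number Theory}, vol. 98, pp. 34--46, 2003.
\bibitem{Schmitt} C. Schmitt, ``Uniformly thin bases of order two,'' \emph{Acta Arith.}, vol. 124, pp. 17--26, 2006.
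\bibitem{Nathanson} M. B. Nathanson, ``Supersequences, rearrangements of sequences, and the spectrum of bases in additive number theory,'' \emph{J. Number Theory}, vol. 129, pp. 1608--1621, 2009.
\bibitem{Kohonen} J. Kohonen, ``An improved lower bound for finite additive 2-bases,'' \emph{J. Number Theory}, vol. 174, pp. 518--524, 2017.
\bibitem{CRV} J. Cilleruelo, I. Z. Ruzsa, and C. Vinuesa, ``Generalized Sidon sets,'' \emph{Adv. Math.}, vol. 225, pp. 2786--2807, 2010.
\bibitem{Kravitz} N. Kravitz, ``Generalized difference sets and autocorrelation integrals,'' \emph{Acta Arith.}, vol. 199, pp. 199--219, 2021.
\bibitem{Fujiwara} Y. Fujiwara, ``Self-synchronizing pulse position modulation with error tolerance,'' \emph{IEEE Trans. Inf. Theory}, vol. 59, 2013, arXiv:1301.3369.
\bibitem{Levenshtein} V. I. Levenshtein, ``One method of constructing quasilinear codes providing synchronization in the presence of errors,'' \emph{Probl. Inf. Transm.}, vol. 7, pp. 215--222, 1971.
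\bibitem{DMP} A. A. Davydov, S. Marcugini, and F. Pambianco, ``New upper bounds for binary linear covering codes,'' arXiv:2511.02542, 2025.
\bibitem{Haight} J. A. Haight, ``Difference covers which have small $k$-sums for any $k$,'' \emph{Mathematika}, vol. 20, pp. 109--118, 1973.
\bibitem{HIKR} S. Halevi, Y. Ishai, E. Kushilevitz, and T. Rabin, ``Additive randomized encodings and their applications,'' in \emph{Proc. CRYPTO}, 2023.
\bibitem{BEGI} N. Bitansky, S. Erabelli, R. Garg, and Y. Ishai, ``Shuffling is universal: Statistical additive randomized encodings for all functions,'' Cryptology ePrint Archive, 2025.
\bibitem{Singer} J. Singer, ``A theorem in finite projective geometry and some applications to number theory,'' \emph{Trans. Amer. Math. Soc.}, vol. 43, pp. 377--385, 1938.
\bibitem{Feller} W. Feller, \emph{An Introduction to Probability Theory and Its Applications}, vol. II, 2nd ed. New York: Wiley, 1971.
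\bibitem{Yu} G. Yu, ``A new upper bound for finite additive $h$-bases,'' \emph{J. Number Theory}, vol. 156, pp. 95--104, 2015.
\end{thebibliography}

\end{document}
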